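\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[textwidth=16cm,textheight=23cm,centering]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Av}{\mathrm A}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\dist}{dist}

\title[Embedding amenable group actions]{An Embedding Theorem for Arbitrary Actions of Amenable Groups}
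\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a countable amenable group $G$ act on a compact metrizable space $X$, with dynamical dimension $\dim(X,G)$ in the sense of Meyerovitch. We prove that the orbit map $X\to([0,1]^n)^G$ of a generic $f\in C(X,[0,1]^n)$ is an embedding whenever $n>2\dim(X,G)+10$. Nothing else is assumed about the group or the action. The optimal condition $n>2\dim(X,G)$ suffices if there are open sets of arbitrarily small capacity that meet every orbit, for instance under the marker property or the uniform Rokhlin property. The generic embedding theorem characterizes amenability: for a nonamenable group it fails, for every $n$, on the shift $[0,1]^G$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By the Menger--N\"obeling theorem, a generic continuous map from a compact metrizable space $K$ to $[0,1]^n$ is an embedding as soon as $\dim K<n/2$ \cite{HW}. The dynamical version of this statement concerns an action of a countable group $G$ on a compact metrizable space $X$. An observable $f\colon X\to[0,1]^n$ has the orbit map
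\[
 I_f\colon X\longrightarrow([0,1]^n)^G,\qquad I_f(x)=(f(gx))_{g\in G},
\]
and one wants to know how large $n$ must be for $I_f$ to be injective.

For a long time the answer was sought in terms of mean dimension. Lindenstrauss \cite{Lin} showed that $\mdim<n/36$ is enough for extensions of infinite minimal $\bbZ$-systems. Gutman and Tsukamoto \cite{GT} reached the threshold $n/2$, which is optimal \cite{LT}, and Gutman, Qiao and Tsukamoto \cite{GQT} treated $\bbZ^k$-actions with the marker property. For general amenable groups, the results in this line require the action to be tiled by Rokhlin towers. Lanckriet and Szab\'o \cite{LS} considered extensions of almost finite actions. Naryshkin \cite{Nar} obtained the threshold $n/2$ for free actions that have both the uniform Rokhlin property and comparison, and Gutman and Liu \cite{GutLiu} proved genericity under the same hypotheses. Finite-dimensional spaces are covered by \cite{GLM}.

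Dranishnikov and Levin \cite{DL} showed that mean dimension cannot govern arbitrary actions. Meyerovitch \cite{Mey} then introduced the dynamical dimension $\dim(X,G)$. He proved that an embedding into $([0,1]^n)^G$ forces $\dim(X,G)\le n$. He also proved that if $\dim(X,G)<n/2$, then a generic orbit map is an isomorphism for each invariant measure, which gives injectivity for distal systems. Shi \cite{Shi} obtained injectivity for all actions of $\bbZ$ under the same inequality. His proof uses the order of $\bbZ$ and the bounded boundaries of intervals.

We prove an embedding theorem for all actions of all countable amenable groups. To state it, define the \emph{marker density}
\[
 \md(X,G)=\inf\Bigl\{\sup_{\mu\in\Prob(X,G)}\mu(W):\ W\subset X\text{ open},\ GW=X\Bigr\}\in[0,1],
\]
where $\Prob(X,G)$ is the set of invariant Borel probability measures.

\begin{theorem}\label{thm:main}
Let a countable amenable group $G$ act on a nonempty compact metrizable space $X$, and let $n\ge1$. If
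\[
 \dim(X,G)+5\md(X,G)<\frac n2,
\]
then the maps $f$ for which $I_f$ is an embedding form a dense $G_\delta$ subset of $C(X,[0,1]^n)$.
\end{theorem}

\begin{corollary}\label{cor:all}
The conclusion of Theorem~\ref{thm:main} holds for every action of a countable amenable group and every $n>2\dim(X,G)+10$. In particular, the least $n\geq1$ for which $X$ embeds into $([0,1]^n)^G$ lies between $\dim(X,G)$ and $2\dim(X,G)+11$.
\end{corollary}

The group may have exponential growth and need not be finitely generated. The action may have arbitrary stabilizers. The coefficient $2$ is optimal for every $G$. For the systems usually considered in mean dimension theory, the additive term disappears.

\begin{corollary}\label{cor:sharp}
Let $G$ be countably infinite and amenable. Suppose that some factor of $(X,G)$
\begin{enumerate}[label=\textup{(\alph*)}]
\item has the marker property, or
\item has the uniform Rokhlin property, or
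\item has no finite orbits and at most countably many minimal subsets, or
\item has no finite orbits and has the small boundary property.
\end{enumerate}
Then the conclusion of Theorem~\ref{thm:main} holds whenever $\dim(X,G)<n/2$.
\end{corollary}

Case (b) removes the comparison hypothesis from the theorems of Naryshkin and of Gutman and Liu; see Section~\ref{sec:app}. The class of groups in Corollary~\ref{cor:all} is the largest possible one.

\begin{theorem}\label{thm:char}
A countable group $G$ is amenable if and only if, for every $G$-system with $\dim(X,G)<\infty$, there is an $n$ such that $I_f$ is an embedding for a dense set of $f\in C(X,[0,1]^n)$.
\end{theorem}

For $G=\bbZ$, Shi's theorem shows that the term $5\md(X,G)$ can be dropped. Our method does not recover this, and we do not know whether the term can be dropped for all amenable groups.

\subsection{Idea of the proof}

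Suppose that $I_f(x)=I_f(y)$. Counting dimensions on F\o lner sets shows only that the orbits of $x$ and $y$ are far apart on a set of small density. In a group of exponential growth this set can branch like a tree, and further counting does not exclude it. We therefore record the missing information elsewhere in the orbit.

First we construct a map $f$ whose unwanted collisions lie over a closed set of small capacity in the image $Y=I_f(X)$. The map writes digits on many scales, using disjoint families of walls as in Ostrand's method \cite{Ost}, which is also the basis of \cite{Mey}. The point of working in $Y$ is that every construction made there is automatically the same for $x$ and $y$. We also create a syndetic open set in $Y$ at each point of which three further bits can be written. This reserve, together with a flag that marks the exceptional set, accounts for the term $5\md(X,G)$.

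Next we move the exceptional set into the reserve. For zero-dimensional spaces this could be done with the comparison theorem of Glasner and Liu \cite{GlaLiu}. From their work we borrow the plan of proving an implication of the type $3a\le2b\Rightarrow a\le b$ and using it to absorb a remainder that has many disjoint copies. Our space $Y$ may be connected and infinite-dimensional, so the proofs are different. Two competing families of moves define a graph. Where this graph is a forest, we orient it by F\o lner averaging, a familiar device for amenable actions on trees (compare \cite{AL,GGKN}). Where it has cycles, we settle the competition by bids given by M\"obius maps that generate a free group. The transitions between the two rules happen along walls, and each wall is paid for by the coordinate that causes it. The result is Theorem~\ref{thm:comp}, a comparison theorem with a universal loss factor of $3$.

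\subsection{Organization of the paper}

Sections~\ref{sec:prelim} and~\ref{sec:tools} contain the definitions and general tools. Section~\ref{sec:merge} shows how to merge two families of moves, and Section~\ref{sec:comp} deduces the comparison theorem. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:app} gives the applications. Section~\ref{sec:sharpness} discusses sharpness and proves Theorem~\ref{thm:char}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}

A \emph{$G$-system} is a nonempty compact metrizable space with a left action of a countable group $G$ by homeomorphisms. The shift action is $(gz)_h=z_{hg}$. We write $[k]=\{1,\dots,k\}$, and $\supp$ denotes closed support. For $J=[a,b]$ with $a<b$, let $r_J\colon\bbR\to[0,1]$ be $0$ on $(-\infty,a]$, $1$ on $[b,\infty)$, and affine on $J$.

For a bounded Borel function $u$ and a nonempty finite set $F\subset G$, put
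\[
 \cp(u)=\sup_{\mu\in\Prob(X,G)}\int u\,d\mu,\qquad
 \Av_Fu(x)=\frac1{|F|}\sum_{v\in F}u(vx).
\]
The \emph{capacity} of a Borel set $A$ is $\cp(A)=\cp(1_A)$.

We often use the following form of the shrinking lemma. Suppose that each point of a closed set $A$ lies in at least $k$ of finitely many open sets $V_i$. Then there are continuous $w_i\colon X\to[0,1]$ with $\supp w_i\subset V_i$, at least $k$ of which equal $1$ at each point of $A$. To see this, shrink the cover of $A$ by the $k$-fold intersections and apply Urysohn's lemma.

\subsection{Dynamical dimension}

For a finite open cover $\cV$, let $\ord(\cV,x)$ be the number of members containing $x$, minus one. Following \cite{Mey}, set
\[
 \dim(X,G)=\sup_{\cU}\ \inf_{\cV\text{ refines }\cU}\cp\bigl(\ord(\cV,\cdot)\bigr),
\]
where $\cU$ and $\cV$ are finite open covers. This invariant is monotone under embeddings and equals $n$ on $([0,1]^n)^G$. For amenable $G$, it vanishes exactly under the small boundary property, and it equals $\mdim(X,G)$ under the uniform Rokhlin property. See \cite[Proposition~3.1 and Theorems~8.1, 5.1, 9.2]{Mey}. These facts are used only in Sections~\ref{sec:app} and~\ref{sec:sharpness}.

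\section{Technical tools}\label{sec:tools}

\subsection{Baire reduction}

For a finite open cover $\cU$, let $\mathcal G(\cU)$ be the set of $f\in C(X,[0,1]^n)$ such that any two points with the same image under $I_f$ lie in a common member of $\cU$. The following reduction is standard; compare \cite[Section~3.1]{Shi}.

\begin{lemma}\label{lem:baire}
If every $\mathcal G(\cU)$ is dense, then the maps $f$ with $I_f$ an embedding form a dense $G_\delta$ set.
\end{lemma}

\begin{proof}
The pairs lying in no common member of $\cU$ form a compact set, so the complement of $\mathcal G(\cU)$ is closed. The set in question is the intersection of the sets $\mathcal G(\cU)$ along a sequence of covers with mesh tending to zero.
\end{proof}

\subsection{Capacity estimates}

\begin{lemma}\label{lem:cap}
Let $G$ be amenable and let $X$ be a $G$-system.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $u$ is bounded and upper semicontinuous and $\cp(u)<\rho$, then $\Av_Fu<\rho$ everywhere for all sufficiently left-invariant $F$.
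\item A closed set of capacity less than $\delta$ has a closed neighborhood of capacity less than $\delta$.
\item If $\pi\colon X\to Y$ is a factor map, then $\cp(A)=\cp(\pi^{-1}A)$ for Borel $A\subset Y$.
\item If an open set has positive measure for every invariant measure, then finitely many of its translates cover $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Limits of averages along a F\o lner sequence are invariant, and integration of an upper semicontinuous function is upper semicontinuous in the measure. This gives (i). If (ii) failed, a limit of invariant measures giving mass at least $\delta$ to smaller and smaller closed neighborhoods would give mass at least $\delta$ to the set itself. For (iii), lift an invariant measure from $Y$ and average the lift. For (iv), the complement of the union of all translates is closed and invariant and carries no invariant measure, so it is empty.
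\end{proof}

\subsection{Walls in general position}

The next lemma is a version of the Ostrand--Kolmogorov construction used in \cite[Section~2]{Mey}.

\begin{lemma}\label{lem:walls}
Let $\rho>\dim(X,G)$. Let $E_1,\dots,E_q$ be a closed cover of $X$, with open sets $O_i\supset E_i$. There are continuous functions $t_{c,i}\colon X\to\bbR$, for $0\le c\le n$ and $i\in[q]$, such that $t_{c,i}>4$ on $E_i$, $t_{c,i}<-4$ off $O_i$, and the function
\[
 \kappa(x)=\#\{(c,i):|t_{c,i}(x)|\le4\}
\]
satisfies $\cp(\kappa)<\rho$.
\end{lemma}

\begin{proof}
Choose $\cV$ refining all the covers $\{O_i,X\setminus E_i\}$, with $\cp(\ord(\cV,\cdot))<\rho$. Take a subordinate partition of unity $(\phi_V)$. The function $\psi_i=\sum_{V\cap E_i\ne\varnothing}\phi_V$ is $1$ on $E_i$ and $0$ off $O_i$. Choose $b_{c,i}\in(0,1)$ which, together with $1$, are rationally independent.

Regard $\psi_i$ as a linear function on the simplex with vertex set $\cV$. On a face with $k$ vertices, no $k$ of the equations $\psi_i=b_{c,i}$ have a common solution. Indeed, their left sides and $\sum_V\phi_V=1$ are $k+1$ rational linear forms in $k$ variables, and so satisfy a nontrivial rational relation. By compactness the same is true of the inequalities $|\psi_i-b_{c,i}|\le\epsilon$ for small $\epsilon>0$. For small $\epsilon$, the functions $t_{c,i}=4(\psi_i-b_{c,i})/\epsilon$ therefore have the required values and give $\kappa\le\ord(\cV,\cdot)$.
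\end{proof}

For $c\in[n]$ we define the \emph{margin} and the \emph{label}
\begin{equation}\label{eq:label}
 m_c(x)=\min_i|t_{c,i}(x)|,\qquad \iota_c(x)=\min\{i:t_{c,i}(x)>0\}.
\end{equation}
Then $m_c$ is continuous, $\iota_c$ is locally constant on $\{m_c>0\}$, and $x\in O_{\iota_c(x)}$.

\section{Merging two packings}\label{sec:merge}

In this section and the next, $H$ is a countable amenable group and $Y$ is an $H$-system.

\begin{definition}
A \emph{packing} in an open set $B\subset Y$ is a finite indexed family of pairs $(V_i,g_i)$, with $V_i\subset Y$ open and $g_i\in H$, such that the sets $g_iV_i$ are pairwise disjoint subsets of $B$. The \emph{multiplicity} at $y$ of a finite list of packings is the total number of their pairs with $y\in V_i$.
\end{definition}

\begin{lemma}\label{lem:split}
Suppose that a list of packings has multiplicity at least $2k$ on a closed set $A$. Then each $V_i$ contains pairwise disjoint open sets $V_i^1,\dots,V_i^k$ such that $A\subset\bigcup_iV_i^j$ for every $j\in[k]$.
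\end{lemma}

\begin{proof}
Choose continuous $w_i\colon Y\to[0,1]$ supported in $V_i$ with $\sum_iw_i\ge2k$ on $A$. Put
\[
 V_i^j=\{w_i>0\}\cap\{2j-2<w_1+\dots+w_i<2j\}.
\]
A point of $A$ lies in $V_i^j$ for the first $i$ at which the partial sum exceeds $2j-2$.
\end{proof}

Replacing each $(V_i,g_i)$ by the pairs $(V_i^j,g_i)$ turns packings into packings.

\begin{lemma}\label{lem:free}
The tuples that freely generate a free subgroup of $\mathrm{PSL}_2(\bbR)$ are dense in $\mathrm{PSL}_2(\bbR)^k$.
\end{lemma}

\begin{proof}
The group contains free subgroups of every finite rank. Hence each nontrivial word equals the identity only on a proper analytic subset of this connected manifold. Apply Baire's theorem.
\end{proof}

\begin{proposition}\label{prop:merge}
Suppose that two packings in $B$ have multiplicity at least $6k$ on a closed set $A$. Then there are disjoint closed sets $P^+,P^-\subset B$ with the following property. Let $\beta\colon Y\to[-1,1]$ be continuous with $\beta=\pm1$ on $P^\pm$, and let $N$ be an open neighborhood of the closure of $\{|\beta|<1\}$. Then there are a packing in $B$ and a packing in $N$ which together have multiplicity at least $k$ on $A$.
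\end{proposition}

\begin{proof}
\textbf{Step 1: Reduction.}
It suffices to pass from multiplicity $3$ to multiplicity $1$, with the new packings obtained by shrinking the given sets. Indeed, Lemma~\ref{lem:split} gives $3k$ covers of $A$. Put three of them on each sheet $Y\times\{a\}$ of the $(H\times\bbZ/k\bbZ)$-system $Y\times\bbZ/k\bbZ$, and replace $g_i$ by $(g_i,-a)$. We get two packings in $B\times\{0\}$ of multiplicity at least $3$ on $A\times\bbZ/k\bbZ$. Apply the special case, with $\beta=1$ on the other sheets, and project to $Y$.

So let the pairs be $(V_i,g_i)$, $i\in I$, and let the sign $\sigma_i\in\{\pm1\}$ record the packing to which $i$ belongs. Choose continuous $w_i\colon Y\to[0,1]$ supported in $V_i$, at least three of which equal $1$ at each point of $A$. Choose a finite $F\subset H$ with
\[
 |F\cup g_i^{-1}g_jF|<\tfrac65|F|\qquad(i,j\in I),
\]
and order it. We use bipartite graphs whose vertices are \emph{sources} $v\in F$ and \emph{targets} $u\in H$. The edge $(v,i)\in F\times I$ joins the source $v$ to the target $g_iv$. Parallel edges count as a cycle. For $0\le t<1$ let
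\[
 \Gamma_t(y)=\{(v,i):w_i(vy)>t\}.
\]
In this graph every target meets at most one edge of each sign.

\smallskip
\textbf{Step 2: Trees.}
Root each tree component of $\Gamma_t(y)$ at its first source. Call an edge $(v,i)$ of such a component \emph{awarded} if it leads from $v$ away from the root. A target meets at most one awarded edge. At a source in a tree component, all edges but at most one are awarded. Put
\[
 \tau_i(y)=\frac1{|F|}\sum_{v\in F}\int_0^1
 1\bigl[(v,i)\text{ is awarded in }\Gamma_t(v^{-1}y)\bigr]\,dt.
\]
The integrand depends only on which of finitely many continuous functions of $y$ exceed $t$. Hence $\tau_i$ is continuous. Also $\tau_i\le w_i$.

Suppose that $\sigma_i\ne\sigma_j$ and $g_iy=g_jy'$. With $v'=g_j^{-1}g_iv$ we have $v'^{-1}y'=v^{-1}y$, and the edges $(v,i)$ and $(v',j)$ have the same target. Therefore
\[
 \tau_i(y)+\tau_j(y')\le|F\cup g_i^{-1}g_jF|/|F|<6/5.
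\]
So the closed sets
\[
 P^\pm=\bigcup_{\sigma_i=\pm1}g_i\{\tau_i\ge3/5\}\subset B
\]
are disjoint. Let $A_0=\{y\in A:\max_i\tau_i(y)\le3/5\}$. If $y\in A_0$, then for some $v\in F$ the component of the source $v$ in $\Gamma_0(v^{-1}y)$ contains a cycle. Otherwise the values $\tau_i(y)$ at three indices with $w_i(y)=1$ would add up to at least $2$.

\smallskip
\textbf{Step 3: Patterns.}
Let $\beta$ and $N$ be given. The pairs $(V_i\cap g_i^{-1}N,g_i)$ with $\sigma_i=1$ form a packing in $N$. Let $R$ be the union of the sets $V_i\cap g_i^{-1}N$ in this packing. It remains to cover $A\setminus R$ by one packing in $B$.

A \emph{pattern} is a connected graph $\Gamma\subset F\times I$, with at most one edge of each sign at each target, together with a \emph{core}. The core is either a single source $v_0$, called the anchor, or a simple cycle with a sign $e(u)\in\{\pm1\}$ attached to each of its targets. There are finitely many patterns, say $Q$. Let $O_\Gamma$ be the open set of $y$ such that $\Gamma\subset\Gamma_0(y)$ and, in the two respective cases,
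\[
 v_0y\in R,\qquad\text{or}\qquad
 uy\in\operatorname{int}\{\beta=e(u)\}\ \text{ for all targets $u$ of the cycle}.
\]

Consider a cycle in $\Gamma_0(y)$. If one of its targets has $uy\in N$, then the source $v_0$ of the positive edge at $u$ has $v_0y\in R$. Otherwise $\beta$ is constant, equal to $\pm1$, near each of the points $uy$. By Step~2, the sets $vO_\Gamma$, with $v$ a source of $\Gamma$, therefore cover $A_0$. Choose continuous $\zeta_\Gamma\colon Y\to[0,1]$ supported in $O_\Gamma$ such that the sets $v\{\zeta_\Gamma=1\}$ still cover $A_0$.

\smallskip
\textbf{Step 4: Prices on one pattern.}
Put $\lambda=1/(2Q+2)$ and fix $\epsilon>0$ with $7|F|\epsilon<\lambda/2$. By Lemma~\ref{lem:free}, choose M\"obius maps $\gamma_{i,e}$, for $i\in I$ and $e=\pm1$, that freely generate a free group. Take $\gamma_{i,e}$ so close to the translation by $2e\sigma_i\epsilon$ that, on $[-1,2]$, it and its inverse are increasing and differ by less than $\epsilon$ from this translation and its inverse. Define the \emph{bid} at price $t$ by
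\[
 b_i(t,\theta)=\tfrac{1+\theta}2\gamma_{i,1}(t)+\tfrac{1-\theta}2\gamma_{i,-1}(t)
 \qquad(-1\le\theta\le1).
\]
It is increasing in $t$ and satisfies
\begin{equation}\label{eq:bid}
 |b_i(t,\theta)-t|<3\epsilon,\qquad b_i(t,\sigma_i)>t>b_i(t,-\sigma_i).
\end{equation}

Consider a core cycle with sources $v_0,\dots,v_r=v_0$ and targets $u_1,\dots,u_r$. Let the edges at $u_l$ be $(v_{l-1},j_l)$ and $(v_l,i_l)$. Put
\[
 \omega_l=\gamma_{i_l,e(u_l)}^{-1}\gamma_{j_l,e(u_l)},\qquad \omega=\omega_r\cdots\omega_1.
\]
Since $i_l\ne j_l$ and $j_{l+1}\ne i_l$, the word $\omega$ is reduced. So $\omega$ is not the identity and has at most two fixed points. There is thus an interval $J=[t_1-\lambda,t_1]\subset[0,1]$ containing no fixed point of any of these maps $\omega$.

We claim that for every pattern there are continuous functions $p_{\Gamma,v}\colon J\to\bbR$, indexed by its sources, with $|p_{\Gamma,v}(t)-t|<\lambda/2$ and the following property. Every source $v$ other than the anchor has an edge $(v,i)\in\Gamma$ whose target $u$ meets a second edge $(v',j)\in\Gamma$, and
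\begin{equation}\label{eq:win}
 b_i\bigl(p_{\Gamma,v}(t),\beta(uy)\bigr)>b_j\bigl(p_{\Gamma,v'}(t),\beta(uy)\bigr)
 \qquad(t\in J,\ y\in O_\Gamma).
\end{equation}

Give an anchor the price $t$. On a core cycle put $p_0=t$ and $p_l=\omega_l(p_{l-1})+\eta$, with $|\eta|\le\epsilon$, and give $v_l$ the price $p_l$ for $0\le l<r$. If $\omega(t)<t$ on $J$, take $\eta>0$ so small that $p_r<t$ on $J$. Then \eqref{eq:win} holds for $v_l$ at $u_l$, for $1\le l\le r$. If $\omega(t)>t$ on $J$, take $\eta<0$ so close to zero that $p_r>t$ on $J$. Then \eqref{eq:win} holds for $v_{l-1}$ at $u_l$.

Each remaining source shares a target with a source closer to the core. Give it the price of that source plus $7\epsilon$. Then \eqref{eq:win} follows from \eqref{eq:bid}. All prices are within $7|F|\epsilon$ of $t$, and the claim is proved.

\smallskip
\textbf{Step 5: The lowest price.}
Let $t_*$ be the midpoint of $J$, and define the continuous function
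\[
 p(y)=\min\Bigl\{t_*,\ \min_{\Gamma,v}p_{\Gamma,v}\bigl(t_1-\lambda\zeta_\Gamma(v^{-1}y)\bigr)\Bigr\}.
\]
A term with $\zeta_\Gamma=0$ is larger than $t_*$, and a term with $\zeta_\Gamma=1$ is smaller. In particular $p<t_*$ on $A_0$. Put $\hat b_i(y)=b_i(p(y),\beta(g_iy))$. Let $V_i'$ be the set of $y$ with $w_i(y)>0$ such that
\[
 \hat b_i(y)>\hat b_j(y')\quad\text{whenever }\sigma_j\ne\sigma_i\text{ and }y'=g_j^{-1}g_iy\in\supp w_j.
\]
These sets are open, and $(V_i',g_i)_{i\in I}$ is a packing in $B$.

Let $y\in A\setminus R$. Suppose first that $p(y)=t_*$. Then $y\notin A_0$, so $\tau_i(y)>3/5$ for some $i$. Hence $w_i(y)>0$ and $\beta(g_iy)=\sigma_i$. By \eqref{eq:bid}, $\hat b_i(y)>t_*>\hat b_j(y')$ for every competitor $(j,y')$. So $y\in V_i'$.

Suppose next that $p(y)<t_*$. Then $p(y)=p_{\Gamma,v}(t)$ for some $\Gamma$ and $v$, where $y_0=v^{-1}y\in O_\Gamma$ and $t=t_1-\lambda\zeta_\Gamma(y_0)$. Since $y\notin R$, the source $v$ is not an anchor. Take $i,j,v'$ as in \eqref{eq:win}. Then $w_i(y)>0$. The only competitor is $(j,v'y_0)$, because the pairs of sign $\sigma_j$ form a packing. We have $p(v'y_0)\le p_{\Gamma,v'}(t)$, and bids increase with the price. So \eqref{eq:win} gives $y\in V_i'$.
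\end{proof}

\section{A comparison theorem}\label{sec:comp}

In this section $H$ is generated by a finite symmetric set $S$ containing the identity.

\begin{theorem}\label{thm:comp}
For every $k\ge1$ there is $\delta=\delta(|S|,k)>0$ with the following property. Let $Y$ be an $H$-system, $A\subset Y$ closed and $B\subset Y$ open. If
\[
 Y=A\cup SB\qquad\text{and}\qquad\cp(A)<\delta,
\]
then there are three packings in $B$ with multiplicity at least $k$ on $A$.
\end{theorem}

Say that a closed set is \emph{$(c,M)$-placed} in $B$ if some $c$ packings in $B$ have multiplicity at least $M$ on it.

\subsection{Reducing the number of packings}

\begin{lemma}\label{lem:reduce}
For all $c,k\ge1$ there is an integer $M(c,k)$ with the following property. Let $Y$ be a subsystem of $[0,1]^H$ and let $B=\{y\in Y:y_{1_H}>0\}$. Every closed set that is $(c,M(c,k))$-placed in $B$ is $(3,k)$-placed in $B$.
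\end{lemma}

\begin{proof}
Let $r=\lceil c/2\rceil$. Since $r+1<c$ for $c\ge4$, it suffices to show that a $(c,6kr)$-placed set $A$ is $(r+1,k)$-placed.

Group the packings into $r$ pairs, adding an empty packing if necessary. By shrinking, write $A=A_1\cup\dots\cup A_r$, where $A_l$ is closed and the $l$-th pair has multiplicity at least $6k$ on $A_l$. Proposition~\ref{prop:merge} gives sets $P_l^\pm$. There are a finite $F\subset H$ and $\epsilon>0$ such that, for each $l$, any point of $P_l^+$ and any point of $P_l^-$ differ by more than $\epsilon$ at some coordinate in $F$.

Choose pairwise disjoint finite sets $E_{l,g}\subset(0,1)$, for $l\in[r]$ and $g\in F$, each cutting $[0,1]$ into intervals shorter than $\epsilon$. Take $\tau>0$ so small that their $\tau$-neighborhoods are pairwise disjoint subsets of $(0,1)$. Put
\[
 U_{l,g}=\{y:\dist(y_g,E_{l,g})<\tau\},\qquad N_l=\bigcup_{g\in F}U_{l,g}.
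\]
All the pairs $(U_{l,g},g)$ together form a single packing in $B$.

The closed set
\[
 C_l=\{y:\dist(y_g,E_{l,g})\ge\tau/2\text{ for all }g\in F\}
\]
splits into finitely many disjoint closed pieces, none of which meets both $P_l^+$ and $P_l^-$. Urysohn's lemma gives a continuous $\beta_l\colon Y\to[-1,1]$ with $\beta_l=\pm1$ on $P_l^\pm$ and $|\beta_l|=1$ on $C_l$. The closure of $\{|\beta_l|<1\}$ lies in $N_l$. Proposition~\ref{prop:merge} now gives a packing in $B$ and a packing in $N_l$, with multiplicity at least $k$ on $A_l$.

Replace each pair $(V,h)$ of the packing in $N_l$ by the pairs $(V\cap h^{-1}U_{l,g},gh)$, $g\in F$. This does not decrease multiplicities. The new pairs, for all $l$ together, form one packing in $B$.
\end{proof}

\subsection{Producing large multiplicity}

\begin{lemma}\label{lem:flow}
Put $c=|S|+2$ and let $M\ge1$. Suppose that $Y=A\cup D$, with $A$ closed, $D$ open and $\cp(A)<1/(M+c+1)$. Then there is an integer $C$ such that, for every $T\ge1$, the set $A$ is the union of a closed set that is $(c,M)$-placed in $D$ and a closed set that is $(C,T)$-placed in $Y$.
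\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cap}, there are a continuous $a\ge0$, equal to $M+c+1$ on $A$, and a finite $F\subset H$ with $\Av_Fa<1$. Telescoping along words in $S$, write
\[
 a-\Av_Fa=\sum_{s\in S}(\Phi_s-\Phi_s\circ s^{-1})
\]
with continuous $\Phi_s$. After adding constants we may assume $\Phi_s\ge0$. With $\Phi=\sum_{s\in S}\Phi_s$ we get
\begin{equation}\label{eq:flow}
 a+\sum_{s\in S}\Phi_s\circ s^{-1}<1+\Phi.
\end{equation}

Adjoin to $S$ a symbol $*$ that acts as the identity. Put $\ell_*=a$ and $\Phi_*=c+1$, and put $\ell_s=\Phi_s\circ s^{-1}$ for $s\in S$. A label $(s,j)$, with $j$ a positive integer, is an \emph{input} at $y$ if $j<\ell_s(y)$. It is an \emph{output} at $y$ if $j<\Phi_s(y)$. Let $C$ be the number of labels that are outputs somewhere. Order these labels, and order $S\cup\{*\}$.

Fix $0<\epsilon\le1/(1+\max\Phi)$. Assign to the input $(s,j)$ at $y$ the open interval
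\[
 (1+\epsilon)\Bigl(\sum_{s'<s}\ell_{s'}(y)+(j-1,j)\Bigr).
\]
These intervals are disjoint, and by \eqref{eq:flow} they lie in $(0,\Phi(y)+2)$. Give the output $(s,j)$ the weight $\min\{1,\Phi_s(y)-j\}$. The total weight is at least $\Phi(y)-|S|+c=\Phi(y)+2$. \emph{Link} an input to an output if the sum of the weights up to and including that output lies in the interval of the input. The weights are at most $1$ and the intervals are longer than $1$, so every input is linked to some output. Each output is linked to at most one input. A given link exists on an open set of points $y$.

A \emph{route} from $y$ starts at an input $(*,j)$ at $y$ with $c<j\le c+M$. It alternately follows a link and passes from an output $(s,j')$ at a point $z$ to the input $(s,j')$ at $sz$. It ends at an output, and its length is the number of its links. The starting labels are never outputs. Tracing backwards, we see that at most one route ends at a given output at a given point.

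A sequence of labels determines the open set $V$ of points from which it is a route, and an element $g$ carrying the starting point to the final point. By backward uniqueness, the pairs $(V,g)$ of routes of length at most $T$ with a fixed last label form a packing. This gives $C$ packings in $Y$. Keeping only the last labels $(*,j)$, $j\le c$, and intersecting $V$ with $g^{-1}D$, gives $c$ packings in $D$.

A route can be prolonged unless it ends with a label $(*,j)$ at a point outside $A$, and such a point lies in $D$. Let $y\in A$. Either each of the $M$ starting inputs at $y$ has a route of length at most $T$ that ends in this way, or some route from $y$ has length $T$. In the first case the $c$ packings have multiplicity at least $M$ at $y$. In the second case, the initial segments of the route show that the $C$ packings have multiplicity at least $T$ at $y$. Both multiplicity conditions are open, so shrinking finishes the proof.
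\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Put
\[
 c=|S|+2,\qquad k'=M(6,k),\qquad M=M(c|S|,k'),\qquad \delta=\frac1{|S|^2(M+c+1)}.
\]
Choose a continuous $\psi\colon Y\to[0,1]$ with $\{\psi>0\}=B\setminus SA$. Let
\[
 \tilde Y=I_\psi(Y)\subset[0,1]^H,\qquad
 \tilde B=\{y\in\tilde Y:y_{1_H}>0\},\qquad
 \tilde A=\tilde Y\setminus S\tilde B.
\]
Since $Y=A\cup SB$, we have $A\subset I_\psi^{-1}\tilde A\subset S^2A$. So $\cp(\tilde A)<1/(M+c+1)$ by Lemma~\ref{lem:cap}(iii). Packings pull back under $I_\psi$, so it suffices to show that $\tilde A$ is $(3,k)$-placed in $\tilde B$.

By Lemma~\ref{lem:cap}(iv), some number $d$ of translates of $\tilde B$ cover $\tilde Y$. A packing in a union of $d'$ translates of $\tilde B$ can be cut up and translated into $d'$ packings in $\tilde B$, without loss of multiplicity.

Apply Lemma~\ref{lem:flow} with $D=S\tilde B$ to obtain $C$, and then take $T=M(Cd,k')$. The set $\tilde A$ is the union of two closed sets that are respectively $(c|S|,M)$-placed and $(Cd,T)$-placed in $\tilde B$. By Lemma~\ref{lem:reduce}, both are $(3,k')$-placed. Hence $\tilde A$ is $(6,k')$-placed, and one more application of Lemma~\ref{lem:reduce} completes the proof.
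\end{proof}

\section{Proof of the embedding theorem}\label{sec:proof}

Assume the hypotheses of Theorem~\ref{thm:main}. Fix a finite open cover $\cU$, a map $f^0\in C(X,(0,1)^n)$, and $\varepsilon>0$ so small that $f^0(X)\subset[3\varepsilon,1-3\varepsilon]^n$. By Lemma~\ref{lem:baire}, it suffices to find a member of $\mathcal G(\cU)$ within $3\varepsilon$ of $f^0$.

Choose $\rho>\dim(X,G)$, $\alpha>\md(X,G)$ and $\gamma>0$ with
\begin{equation}\label{eq:budget}
 2(\rho+5\alpha)+5\gamma<n.
\end{equation}
Take an open set $W$ with $GW=X$ and $\cp(W)<\alpha$. Choose an open cover $O_1,\dots,O_q$ refining $\cU$, and elements $s_i\in G$, such that $\overline{O_i}\subset s_iW$ and $f^0$ oscillates by less than $\varepsilon$ on $O_i$. Take a closed cover $E_i\subset O_i$, and let $t_{c,i},\kappa,m_c,\iota_c$ be as in Lemma~\ref{lem:walls} and \eqref{eq:label}.

Define $P=q+n$ \emph{test functions}
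\[
 \varphi_i=r_{[0,1]}(t_{0,i})\quad(i\in[q]),\qquad
 \varphi_{q+c}=r_{[1,2]}(m_c)\quad(c\in[n]),
\]
and put $\lambda(x)=\#\{j:0<\varphi_j(x)<1\}$. Call a pair $(x,y)$ \emph{discordant} if $\{\varphi_j(x),\varphi_j(y)\}=\{0,1\}$ for some $j$. This is a closed condition. If $(x,y)$ is not discordant, then $x$ and $y$ lie in a common member of $\cU$, and
\begin{equation}\label{eq:pin}
 m_c(x)\ge2\ \Longrightarrow\ m_c(y)>1.
\end{equation}

\subsection{Peaks}\label{ss:peaks}

We first select the coordinates that will be held in reserve. Order the set $\Xi=[n]\times[q]$. For $\xi=(c,i)$, let $m_\xi(x)=m_c(s_ix)$ if $\iota_c(s_ix)=i$, and let $m_\xi(x)=0$ otherwise. This function is continuous and vanishes off $W$. Put
\[
 \Sigma_\xi=\sum_{\xi'\le\xi}r_{[3,4]}(m_{\xi'}),\qquad
 \Sigma=\sum_{\xi\in\Xi}r_{[3,4]}(m_\xi).
\]
For every invariant $\mu$ we have $\int\Sigma\,d\mu\ge n-\rho>4\alpha$. Since $\Sigma$ vanishes off $W$, it follows that $\mu\{\Sigma>4\}>0$. By Lemma~\ref{lem:cap}(iv), finitely many translates of $\{\Sigma>4\}$ cover $X$.

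For $\ell\in[4]$ put $p_\ell=1.2(\ell-1)$. Let $T_\ell\colon\bbR\to[0,1]$ be continuous, equal to $1$ exactly on $[p_\ell,p_\ell+1]$, and positive exactly on $(p_\ell-0.1,p_\ell+1.1)$. These four open intervals are disjoint. Define
\begin{equation}\label{eq:h}
 h_{\xi,\ell}=(-1)^\ell r_{[2,3]}(m_\xi)\,T_\ell(\Sigma_\xi),\qquad
 h_c(x)=\sum_{i,\ell}h_{(c,i),\ell}(s_i^{-1}x).
\end{equation}
At most one term of the last sum is nonzero, and it has $i=\iota_c(x)$.

Call $\xi$ a \emph{peak of type $\ell$} of $x$ if $|h_{\xi,\ell}(x)|=1$. Its sign is $(-1)^\ell$. If $\Sigma(x)>p_\ell$, then the first $\xi$ with $\Sigma_\xi(x)>p_\ell$ is a peak of type $\ell$. Along $\Xi$, the types of the peaks are therefore nondecreasing, begin with $1$, and skip no value. Consequently, \emph{the set of peaks and their signs determine their types}.

Put
\[
 \Lambda_0(x)=\lambda(x)+\#\{c:m_c(x)<1\text{ or }h_c(x)\ne0\}.
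\]
The closed sets $Q_\xi=\{m_\xi\ge4,\ \Sigma_\xi\le4.7\}$ satisfy $\sum_\xi1_{Q_\xi}\le4\cdot1_W$. If $h_c(x)\ne0$, then either $2<m_c(x)<4$, or $x\in s_iQ_{(c,i)}$ with $i=\iota_c(x)$. The ranges $m_c<1$, $1<m_c<2$ and $2<m_c<4$ are disjoint, so
\[
 \Lambda_0\le\kappa+\sum_{(c,i)\in\Xi}1_{s_iQ_{(c,i)}}.
\]
The right side is upper semicontinuous and has capacity less than $\rho+4\alpha$. Also $\cp(\overline{O_i})<\alpha$. By Lemma~\ref{lem:cap}(i), there is a finite $K\subset G$ with
\begin{equation}\label{eq:K}
 \Av_K\Lambda_0\le\rho+4\alpha,\qquad \Av_K1_{O_i}\le\alpha\quad(i\in[q]).
\end{equation}

Choose a finite symmetric set $S$ containing $K$, the identity and all $s_i$, such that $S\{\Sigma>4\}=X$. Let $H$ be the subgroup generated by $S$. For the rest of this section, capacities refer to $H$.

\subsection{Digits}

Choose pairwise disjoint nondegenerate closed intervals $J_\xi\subset(0,1/2)$, $\xi\in\Xi$. Take an integer $R\ge2$ such that their mutual distances exceed $2/R$. With $\delta$ from Theorem~\ref{thm:comp}, choose an integer $L$ so that
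\begin{equation}\label{eq:L}
 |S|^{R+3}\,\frac{2P}{\gamma L}<\delta(|S|,2q).
\end{equation}
By amenability, choose successively nonempty finite sets $F_1,\dots,F_L\subset H$ with
\begin{equation}\label{eq:F}
 |K^{-1}F_t|\le\Bigl(1+\frac\gamma n\Bigr)|F_t|,\qquad
 \Bigl|\Bigl(\bigcup_{t'<t}F_{t'}^{-1}F_t\Bigr)\setminus F_t\Bigr|\le\frac\gamma P|F_t|.
\end{equation}
Choose pairwise disjoint nondegenerate closed intervals $J_{t,c,s}\subset(0,1)$, for $t\in[L]$, $c\in[n]$ and $s\in F_t$. The \emph{digits of layer $t$} in coordinate $c$ are the functions
\[
 x\longmapsto r_{J_{t,c,s}}\bigl(\varphi_j(s^{-1}x)\bigr)\qquad(s\in F_t,\ j\in[P]).
\]
A digit is \emph{fractional} at $x$ if its value is neither $0$ nor $1$. The number of fractional digits of layer $t$ is at most the upper semicontinuous function
\[
 \lambda_t(x)=\#\{(c,s,j):s\in F_t,\ \varphi_j(s^{-1}x)\in J_{t,c,s}\}.
\]
Since the intervals are disjoint, $\sum_t\int\lambda_t\,d\mu\le P$ for every $H$-invariant $\mu$. So the closed set
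\[
 Z=\Bigl\{x:\sum_{t=1}^L\Av_{F_t}\lambda_t(x)\ge\gamma L\Bigr\}
\]
has capacity at most $P/(\gamma L)$.

Choose a continuous $\chi_0\colon X\to[0,1]$, equal to $1$ on $Z$, with $\cp(\supp\chi_0)<2P/(\gamma L)$. Put
\[
 \chi(x)=\max_{0\le k\le R}\ \max_{g\in S^k}\bigl(\chi_0(gx)-k/R\bigr)\in[0,1].
\]
Then $\chi=1$ on $Z$, $\chi=0$ off $S^R\supp\chi_0$, and $|\chi(sx)-\chi(x)|\le1/R$ for $s\in S$. The \emph{flag} in coordinate $c$ is the continuous function
\[
 \theta_{c,0}=r_{[0,1]}(m_c)\;r_{J_{(c,\iota_c)}}(\chi).
\]
List the digits in coordinate $c$ as $\theta_{c,1},\theta_{c,2},\dots$, in order of increasing layer, and put
\[
 D_c=\sum_{k\ge0}3^{-k}\theta_{c,k}\in[0,3/2).
\]
If $D_c(x)=D_c(y)$, and $\theta_{c,0},\dots,\theta_{c,k}$ take values in $\{0,1\}$ at both points, then these values agree.

Choose distinct numbers $a_\xi$, $\xi\in\Xi$, with $|a_{(c,i)}-f^0_c|<\varepsilon$ on $O_i$. Choose $\eta>0$ such that $4\eta$ is smaller than $\varepsilon$ and than all their mutual distances. Define
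\[
 u_c=(1-|h_c|)D_c+2h_c,\qquad
 f_c=f_c^0+r_{[0,1]}(m_c)\bigl(a_{(c,\iota_c)}-f_c^0\bigr)+\eta u_c.
\]
Then $f$ is continuous and within $2\varepsilon$ of $f^0$. We have $|u_c|\le2$, and $u_c=\pm2$ exactly when $h_c=\pm1$. On $\{m_c\ge1\}$,
\begin{equation}\label{eq:plateau}
 f_c=a_{(c,\iota_c)}+\eta u_c,
\end{equation}
so on this set $f_c$ determines both $\iota_c$ and $u_c$.

\subsection{The collisions of $f$}

Let $Y=I_f(X)$ and $\pi=I_f\colon X\to Y$. Let $N\subset Y$ be the closed set of points whose fiber contains a discordant pair.

\begin{lemma}\label{lem:small}
We have $\pi^{-1}N\subset S^{R+1}\supp\chi_0$. Consequently $\cp(S^2N)<\delta(|S|,2q)$.
\end{lemma}

\begin{proof}
Call $(v,c)\in G\times[n]$ \emph{clean} for $x$ if, at the point $vx$,
\[
 m_c\ge1,\qquad h_c=0,\qquad \chi\notin J_{(c,\iota_c)}.
\]
If $\pi x=\pi y$ and $(v,c)$ is clean for both points, then $D_c(vx)=D_c(vy)$ by \eqref{eq:plateau}, and both flags lie in $\{0,1\}$.

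Put $\Lambda=\Lambda_0+\#\{c:\chi\in J_{(c,\iota_c)}\}$. The values of $\chi$ on $Kx$ differ by at most $2/R$, so they meet at most one interval $J_{(c,i)}$. The added term is then at most $1_{O_i}$ on $Kx$. By \eqref{eq:K},
\begin{equation}\label{eq:Lambda}
 \Av_K\Lambda\le\rho+5\alpha<n/2.
\end{equation}
Each $v\in F_t$ can be written in $|K|$ ways as $kw$ with $k\in K$ and $w\in K^{-1}F_t$. Hence, by \eqref{eq:F},
\begin{equation}\label{eq:LambdaF}
 \Av_{F_t}\Lambda\le(\rho+5\alpha)\frac{|K^{-1}F_t|}{|F_t|}\le\rho+5\alpha+\frac\gamma2.
\end{equation}

\smallskip
\textbf{Step 1: If $\pi x=\pi y$ and $x,y\notin Z$, then $(x,y)$ is not discordant.}
By the definition of $Z$, there is a layer $t$ with
\[
 \Av_{F_t}\lambda_t(x)+\Av_{F_t}\lambda_t(y)<2\gamma.
\]
A digit of a layer $t'<t$ that is fractional at $vx$, with $v\in F_t$, gives a pair $(w,j)$ with $w=s^{-1}v\in F_{t'}^{-1}F_t$ and $0<\varphi_j(wx)<1$. The value $\varphi_j(wx)$ lies in only one of the intervals $J_{t',c,s}$. So $(w,j)$ determines both the digit and $v$. By \eqref{eq:F}, the number of these fractional digits is at most
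\[
 \sum_{w\in F_t}\lambda(wx)+\gamma|F_t|.
\]

Now count the pairs $(v,c)\in F_t\times[n]$ which, for $x$ or for $y$, are not clean or carry a fractional digit of a layer at most $t$. By \eqref{eq:LambdaF} and \eqref{eq:budget}, their number is at most
\[
 \bigl(2(\rho+5\alpha+\tfrac\gamma2+\gamma)+2\gamma\bigr)|F_t|<n|F_t|.
\]
At any other pair $(v,c)$, the digits of layer $t$ agree at $vx$ and $vy$. Taking $s=v$ gives
\[
 r_{J_{t,c,v}}(\varphi_j(x))=r_{J_{t,c,v}}(\varphi_j(y))\qquad(j\in[P]).
\]
So $(x,y)$ is not discordant.

\smallskip
\textbf{Step 2: If $\pi x=\pi y$ and $y\in Z$, then $x\in S^{R+1}\supp\chi_0$.}
By \eqref{eq:Lambda}, some $(v,c)\in K\times[n]$ is clean for both points. Since $\chi(vy)\ge1-1/R\ge1/2$, the flag at $vy$ is $1$. So the flag at $vx$ is $1$, and $\chi(vx)>0$.

\smallskip
By Step~1 every fiber over $N$ meets $Z$, and Step~2 then gives the inclusion. The capacity bound follows from \eqref{eq:L} and Lemma~\ref{lem:cap}(iii).
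\end{proof}

\begin{lemma}\label{lem:peaks}
If $\pi x=\pi y\notin SN$, then $x$ and $y$ have the same peaks, with the same types.
\end{lemma}

\begin{proof}
Let $\xi=(c,i)$ be a peak of $x$. Then $m_c(s_ix)\ge3$, $\iota_c(s_ix)=i$ and $u_c(s_ix)=\pm2$. The pair $(s_ix,s_iy)$ is not discordant, so $m_c(s_iy)>1$ by \eqref{eq:pin}. By \eqref{eq:plateau}, $\iota_c(s_iy)=i$ and $u_c(s_iy)=u_c(s_ix)$. Thus $\xi$ is a peak of $y$ with the same sign. The argument is symmetric in $x$ and $y$, and the signs determine the types by Section~\ref{ss:peaks}.
\end{proof}

\subsection{The final perturbation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the open set
\[
 B=Y\setminus\bigl(SN\cup\pi\{\Sigma\le3\}\bigr).
\]
Suppose that $\Sigma(x)>4$ and $\pi x\notin SN$. Then $x$ has a peak of type $4$. By Lemma~\ref{lem:peaks}, so does every point of its fiber, and hence $\Sigma\ge3.6$ on that fiber. Thus $\pi x\in B$. Since $S\{\Sigma>4\}=X$, we obtain
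\[
 Y=S^2N\cup SB.
\]

By Lemma~\ref{lem:small} and Theorem~\ref{thm:comp}, there are three packings in $B$ with multiplicity at least $2q$ on $N$. Apply Lemma~\ref{lem:split}. We get finitely many pairs $(V_k,g_k)$, each with a color $j_k\in[q]$ and a number $\ell_k\in[3]$. The pairs with a given number form a packing in $B$, and the sets of a given color cover $N$. Choose continuous $\zeta_k\colon Y\to[0,1]$ supported in $V_k$ such that the sets $\{\zeta_k>0\}$ of each color still cover $N$. For $\ell\in[3]$ and $\tau>0$ put
\[
 \omega_\ell(x)=\sum_{k:\,\ell_k=\ell}\zeta_k(g_k^{-1}\pi x)\,\varphi_{j_k}(g_k^{-1}x),
\]
\[
 f^\tau_c(x)=f_c(x)+\tau\sum_{i\in[q]}\sum_{\ell\in[3]}\omega_\ell(s_i^{-1}x)\,h_{(c,i),\ell}(s_i^{-1}x).
\]
We show that $f^\tau\in\mathcal G(\cU)$ for all small $\tau$. This will finish the proof.

Suppose not. Then there are $\tau_\nu\to0$ and pairs $(x_\nu,y_\nu)$, lying in no common member of $\cU$, with the same image under the orbit map of $f^{\tau_\nu}$. We pass to subsequences freely. Assume that $(x_\nu,y_\nu)\to(x,y)$ and that all $x_\nu$ lie in one set $E_j$. Then $y_\nu\notin O_j$, so $\varphi_j(x_\nu)=1$ and $\varphi_j(y_\nu)=0$. In the limit, $(x,y)$ is discordant and $\pi x=\pi y\in N$.

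Choose $k$ of color $j$ with $\zeta_k(\pi x)>0$, and put $\ell=\ell_k$. For large $\nu$, both $\pi x_\nu$ and $\pi y_\nu$ lie in $\{\zeta_k>0\}$. Replace all the points by their images under $g_k$. Because the pairs with number $\ell$ form a packing, we now have
\[
 \pi x=\pi y\in B,\qquad \omega_\ell(x_\nu)>0,\qquad \omega_\ell(y_\nu)=0.
\]

Since $\Sigma(x)>3>p_\ell$, the point $x_\nu$ has a peak $\xi=(c,i)$ of type $\ell$ for large $\nu$. We may assume that $\xi$ does not depend on $\nu$. At most one term in \eqref{eq:h} is nonzero, so
\[
 |f_c^{\tau_\nu}(s_ix_\nu)-a_\xi|=2\eta+\tau_\nu\omega_\ell(x_\nu)>2\eta.
\]
By continuity, $\xi$ is a peak of type $\ell$ of $x$. By Lemma~\ref{lem:peaks}, it is also one of $y$. Hence $h_{\xi,\ell}(y_\nu)\ne0$ for large $\nu$. This implies $m_c(s_iy_\nu)>2$ and $\iota_c(s_iy_\nu)=i$, and it forces all other terms of \eqref{eq:h} to vanish at $s_iy_\nu$. As $\omega_\ell(y_\nu)=0$, we get
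\[
 |f_c^{\tau_\nu}(s_iy_\nu)-a_\xi|=|f_c(s_iy_\nu)-a_\xi|\le2\eta.
\]
This contradicts $f^{\tau_\nu}(s_ix_\nu)=f^{\tau_\nu}(s_iy_\nu)$.
\end{proof}

\section{Applications}\label{sec:app}

Corollary~\ref{cor:all} follows from Theorem~\ref{thm:main}, the inequality $\md\le1$, and the properties of $\dim(X,G)$ recalled in Section~\ref{sec:prelim}. In the rest of this section, $G$ is countably infinite and amenable.

\subsection{Actions without finite orbits}

\begin{proposition}\label{prop:md}
If $(X,G)$ has no finite orbits, then $\md(X,G)\le\dim(X,G)$.
\end{proposition}

\begin{proof}
Let $\rho>\dim(X,G)$ and $\alpha>0$. Every point has capacity zero, so there is a finite open cover $(O_i)$ with $\cp(\overline{O_i})<\alpha$. Take $m_1$ and $\iota_1$ as in \eqref{eq:label}, and let $u=r_{[0,1]}(m_1)\,\iota_1$. Choose a finite set $K$ with $\Av_K1_{\{m_1\le1\}}<\rho$ and $\Av_K1_{O_i}<\alpha$ for all $i$. The open set
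\[
 W=\{x:u(x)>u(gx)-1\text{ for all }g\in KK^{-1}\}
\]
meets every orbit, because $u$ is bounded. Two points of $Kx\cap W$ with $m_1>1$ have the same label. Hence $\Av_K1_W<\rho+\alpha$, and $\cp(W)\le\rho+\alpha$.
\end{proof}

\begin{corollary}
If $(X,G)$ has no finite orbits and $\dim(X,G)<n/12$, then $I_f$ is an embedding for generic $f\in C(X,[0,1]^n)$. In particular, an action with the small boundary property and no finite orbits embeds into $[0,1]^G$.
\end{corollary}

\subsection{Markers and Rokhlin towers}

The \emph{marker property} asks, for each finite $F\subset G$, for an open set $W$ with $GW=X$ whose $F$-translates are pairwise disjoint. The \emph{uniform Rokhlin property} asks for finitely many disjoint open towers, with arbitrarily invariant shapes, whose complement has arbitrarily small capacity.

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
The marker density of a system is at most that of any factor. So it suffices to show that $\md=0$ in each case.

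In case (a), we have $\cp(W)\le1/|F|$. In case (b), take towers whose shapes have at least $k$ elements and whose complement has capacity less than $1$. The union of their bases has capacity at most $1/k$, and it meets every orbit by Lemma~\ref{lem:cap}(iv). In case (c), choose a point in the $j$-th minimal set and an open neighborhood of it with capacity less than $2^{-j}\epsilon$. The union of these neighborhoods meets every orbit and has capacity at most $\epsilon$. Case (d) follows from Proposition~\ref{prop:md}.
\end{proof}

Under the uniform Rokhlin property, dynamical dimension and mean dimension agree. We therefore obtain the theorems of \cite{Nar} and \cite{GutLiu} without assuming comparison.

\begin{corollary}
If $(X,G)$ has the uniform Rokhlin property and $\mdim(X,G)<n/2$, then $I_f$ is an embedding for generic $f\in C(X,[0,1]^n)$.
\end{corollary}

\section{Sharpness and the role of amenability}\label{sec:sharpness}

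The numerical examples are those of \cite[Section~8]{Shi}. Let $G$ act trivially on the $d$-skeleton of the $(2d+2)$-simplex. The dynamical dimension is $d$. By the van Kampen--Flores theorem \cite[Theorem~5.1.1]{Mat}, there is no equivariant embedding into $([0,1]^{2d})^G$. So the coefficient $2$ in Corollary~\ref{cor:all} cannot be lowered for any group. The minimal $\bbZ$-systems of \cite{LT} have dynamical dimension $n/2$ and do not embed into $([0,1]^n)^{\bbZ}$. So the strict inequality in Corollary~\ref{cor:sharp} is optimal as well.

It remains to show that amenability is necessary.

\begin{proposition}\label{prop:nonamenable}
Let $G$ be countable and nonamenable, let $X=[0,1]^G$, and let $n\ge1$. There is a nonempty open set of maps $f\in C(X,[0,1]^n)$ for which $I_f$ is not injective.
\end{proposition}

\begin{proof}
By F\o lner's criterion, there is a finite $F\subset G$ with $|FE|\ge(n+1)|E|$ for all finite $E\subset G$. Hall's marriage theorem gives an injection
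\[
 \psi\colon G\times\{0,\dots,n\}\to G\qquad\text{with}\qquad\psi(v,c)\in Fv.
\]
Put $\ell(v)=(\psi(v,c)v^{-1})_{c\in[n]}\in F^n$. Choose pairwise disjoint nondegenerate closed intervals $J_\ell\subset[0,1]$, $\ell\in F^n$, and let $r$ map each of them affinely onto $[0,1]$. On the closed set $(\bigcup_\ell J_\ell)^G$ define
\[
 f^0_c(x)=r(x_{\ell_c})\qquad\text{when }x_{1_G}\in J_\ell.
\]
Extend $f^0$ continuously to a map $X\to[0,1]^n$.

The set $Q=\prod_vJ_{\ell(v)}$ is a cube with coordinates $z_v=r(x_v)$. On it we have $f_c^0(vx)=z_{\psi(v,c)}$. Let $\|f-f^0\|_\infty<1/2$, and fix arbitrarily the coordinates outside $\psi(G\times[n])$. The formula
\[
 z_{\psi(v,c)}\longmapsto\tfrac12+f_c^0(vx)-f_c(vx)\qquad(v\in G,\ c\in[n])
\]
defines a continuous self-map of the Hilbert cube formed by the remaining coordinates. By the Schauder--Tychonoff theorem it has a fixed point. At that point all coordinates of $I_f(x)$ equal $1/2$. The coordinate $z_{\psi(1_G,0)}$ was arbitrary, so $I_f$ is not injective.
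\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
For amenable $G$, apply Corollary~\ref{cor:all}. For nonamenable $G$, the shift $[0,1]^G$ has dynamical dimension $1$, and Proposition~\ref{prop:nonamenable} applies for every $n$.
\end{proof}

\end{document}
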